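\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sI}{\mathcal I}
\newcommand{\Q}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\db}{\bar\partial}
\newcommand{\str}{\operatorname{str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title{Long Monads and Vector Bundles on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

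\begin{abstract}
We prove that a vector bundle of rank $r$ on a complex complete intersection of dimension $n>2r$ splits as soon as $2r-1$ consecutive intermediate cohomology modules vanish. These modules may lie anywhere between $H^1_*$ and $H^{n-1}_*$, and the complete intersection may have any multidegree and any singularities. In rank $2$ both numerical hypotheses are optimal, as the spinor and Cayley bundles show. The proof rests on a two-sided syzygy theorem, which holds on every complex projective variety.
\end{abstract}

\section*{Introduction}

We work over $\C$. A vector bundle $\E$ on a projective scheme $X$ of dimension $n$ \emph{splits} if it is a direct sum of line bundles $\sO(t)$. Its intermediate cohomology modules are
$$H^i_*(\E)=\bigoplus_t H^i(X,\E(t)),\qquad 1\le i\le n-1.$$
Horrocks \cite{Ho} showed that a bundle on $\PP^n$ splits when all of them vanish. If the rank $r$ is small, less is needed. By the syzygy theorem of Evans and Griffith \cite{EG}, the vanishing of $H^1_*,\dots,H^{r-1}_*$ suffices. Mohan Kumar, Peterson and Rao \cite{KPR} used monads to show that for $r<2\lfloor n/2\rfloor$ the vanishing of the \emph{inner} modules $H^2_*,\dots,H^{n-2}_*$ suffices. Malaspina and Rao \cite{MR} treat some further vanishing patterns in rank $2$.

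On hypersurfaces of degree at least $2$ even Horrocks' criterion fails. On the quadric $\Q_n$ the spinor bundles are the only obstruction \cite{Kn}, and the criteria of Ottaviani \cite{Ot1} and Malaspina \cite{Ma} involve the cohomology of $\E$ tensored with them. Malaspina also classified the bundles of rank $2$ \cite{Ma} and $3$ \cite{Ma2} without inner cohomology on quadrics. In rank $2$ they all split if $n\geq 6$. In higher degree there is no classification of the arithmetically Cohen--Macaulay (ACM) bundles to start from. The splitting results that we know for these varieties concern ACM bundles themselves. For instance, on a smooth hypersurface of dimension at least $5$ they split in rank $2$ \cite{Kl} and in rank $3$ \cite{Tr}, as predicted by the conjecture of \cite{BGS}.

Our first aim is a criterion that involves only the modules $H^i_*(\E)$ and applies to all ranks and all complete intersections. The main result (Theorem \ref{main}) is the following.

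\begin{quote}\itshape
Let $X\subset\PP^N$ be a complete intersection of dimension $n$ and let $\E$ be a vector bundle on $X$ of rank $r<n/2$. If $H^i_*(\E)=0$ for $2r-1$ consecutive values of $i$ in $\{1,\dots,n-1\}$, then $\E$ splits.
\end{quote}

The number of modules required depends only on the rank. In particular, a rank $2$ bundle on a complete intersection of dimension at least $5$ splits if any three consecutive intermediate modules vanish.

Our second aim is to bound the rank of a bundle presented by a complex of sums of line bundles that extends in both directions. We prove (Theorem \ref{syz}) that if $X$ is any projective variety, and a nontrivial minimal complex of length $p$ has as its only homology a bundle of rank $r$, then:
\begin{enumerate}
\item $n<p+\max(r,\,2r-2)$;
\item $n<p+r$, if the complex has at most one term on one of the two sides of its homology.
\end{enumerate}
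For resolutions this is the bound of Evans and Griffith. For three-term monads see \cite{KPR,Ma} and, in the linear case, \cite{Fl,MMS}.

The bound on ranks is proved in the first section. In the second we apply the Cayley--Hamilton identity to the cohomology operators of Gulliksen and Eisenbud \cite{Gu,Ei}. This shows that a bundle with enough vanishing is presented by a finite complex, and the main theorem follows. The last section deals with rank $2$.

Several of the tools are classical. The truncated cohomology complex goes back to \cite{Ho}, and exterior powers of monads are the method of \cite{KPR}. We represent the Atiyah class of a complex by differentiating its matrices, as in \cite{AL}, and use supertraces as in \cite{Qu}. The derivation of Cayley--Hamilton from the vanishing of $\wedge^{r+1}$ is that of Razmyslov and Procesi \cite{Pr}. Lemma \ref{paths} is a cancellation of Lindstr\"om--Gessel--Viennot type \cite{GV}, and the proof of (2) is modelled on the order ideal argument of \cite{EG}. The link between splitting of an ACM bundle and its extension to a thickening of a hypersurface appears in \cite{KRR}.

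\section{Long Monads on a Projective Variety}

In this section $X$ is a projective scheme of dimension $n$ with an ample line bundle $\sO(1)$.

\begin{definition}
Let $a,b\geq0$. A \emph{long monad of type $(b,a)$} for a vector bundle $\E$ of constant rank is a complex
$$\sL:\quad 0\to\sL^{-b}\to\dots\to\sL^0\to\dots\to\sL^a\to0$$
of finite direct sums of line bundles $\sO(t)$, which is exact except at $\sL^0$, where its homology is $\E$. Its \emph{length} is $p=a+b$. It is \emph{minimal} if all components $\sO(t)\to\sO(t')$ of the differential with $t'\le t$ are zero. It is \emph{trivial} if $\sL^j=0$ for $j\neq0$.
\end{definition}

We allow $\E=0$. Locally, $\sL$ is the direct sum of $\E$ and a split exact complex. Hence the pullback of $\sL$ by any morphism has the pullback of $\E$ as its only homology.

\begin{theorem}\label{syz}
Let $\sL$ be a minimal long monad of type $(b,a)$ and length $p$ for a bundle $\E$ of rank $r$ on $X$. Then $\sL$ is trivial in each of the following cases:
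\begin{enumerate}
\item $n\geq p+\max(r,\,2r-2)$;
\item $n\geq p+r$ and $\min(a,b)\le1$.
\end{enumerate}
\end{theorem}

Restricting to a reduced component of dimension $n$, we may assume that $X$ is integral. We now fix some notation and prove four lemmas.

Let $W$ be a vector space with one basis vector $w$ for each line bundle summand of $\sL$. If $w$ corresponds to a summand $\sO(t)$ of $\sL^j$, we call $t(w)=t$ its \emph{degree} and put $j(w)=j$. We say that $w$ is even or odd according to the parity of $j$. Put
$$\nu_t=\sum_{t(w)=t}(-1)^{j(w)},\qquad\text{so that}\qquad\sum_t\nu_t=r.$$
We write $w'\to w$ if $j(w)=j(w')+1$ and $t(w)>t(w')$. A \emph{path} of length $i\geq 0$ is a sequence $w_0\to w_1\to\dots\to w_i$. Every path has length at most $p$.

Let $R=\C\oplus\bigoplus_{t>0}H^0(X,\sO(t))$ and let $\Omega=\bigoplus_i\Omega^i_{R/\C}$. We denote by $\partial$ the de Rham differential and by $\iota$ the contraction with the Euler field. Thus $\iota$ is the $R$-linear odd derivation with $\iota(\partial f)=\deg(f)f$ for homogeneous $f$. The operator $\Delta=\partial\iota+\iota\partial$ multiplies a homogeneous form by its internal degree. We adjoin an even variable $u$, killed by $\partial$ and $\iota$, and put
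$$B=\Omega[u]\ \subset\ B'=\Omega[u,u^{-1}].$$
The usual sign rule is in force throughout, and brackets are supercommutators.

On the free right $B'$-module $W\otimes B'$ we have the operators $\partial,\iota,\Delta$, the operator $T$ with $Tw=t(w)w$, and the differential $d$ of $\sL$, which is an odd matrix with entries in $R$. They satisfy $[\iota,d]=0$ and $[\Delta,d]=[T,d]$. Set
$$D=d+u\iota,\qquad\delta=[\partial,d],\qquad\Theta=uT+\delta.$$
Then $D^2=0$, so $D$ commutes with $[\partial,D]=\delta+u\Delta$. It also commutes with $\Delta-T$. Therefore
$$[D,\Theta]=0.$$
The operator $\Theta$ is even and $B'$-linear. Its part $\delta$ has entries $\delta_{ww'}\in\Omega^1$, and by minimality $\delta_{ww'}=0$ unless $w'\to w$. We say that a matrix has \emph{weight zero} if its $(w,w')$ entry has internal degree $t(w)-t(w')$. This is the case for $d$ and $\Theta$.

\begin{lemma}\label{diag}
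There is an even invertible matrix $P=(\alpha_{wv})$ of weight zero over $B'$, with inverse $(\beta_{vw})$, such that
$$P^{-1}\Theta P=uT,\qquad P^{-1}DP=u\iota.$$
We have $\alpha_{vv}=\beta_{vv}=1$. The other entries are given by
\begin{align}
\alpha_{wv}&=\frac1{u(t(v)-t(w))}\sum_{w'\to w}\delta_{ww'}\,\alpha_{w'v}&&\text{if }t(w)>t(v),\label{ra}\\
\beta_{vw}&=\frac1{u(t(v)-t(w))}\sum_{w\to w'}\beta_{vw'}\,\delta_{w'w}&&\text{if }t(w)<t(v),\label{rb}
\end{align}
and vanish in the remaining cases.
\end{lemma}

\begin{proof}
Define $P$ by the recursion (\ref{ra}), which says exactly that $\Theta P=P\,uT$. Since $P-1$ strictly raises degrees, $P$ is invertible and $P^{-1}-1$ strictly raises degrees too. The equality $P^{-1}\Theta=uT\,P^{-1}$ then gives (\ref{rb}).

The operator
$$P^{-1}DP-u\iota=P^{-1}dP+uP^{-1}[\iota,P]$$
is $B'$-linear and strictly raises degrees. It commutes with $uT$, because $D$ commutes with $\Theta$ and $\iota$ commutes with $T$. Hence it is zero.
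\end{proof}

By the recursions, $\alpha_{wv}$ vanishes unless there is a path from $v$ to $w$, and then it lies in $u^{-i}\Omega^i$, where $i=j(w)-j(v)$. The same holds for $\beta_{vw}$ and paths from $w$ to $v$, with $i=j(v)-j(w)$.

For a basis vector $v$, let $\pi_v$ be the coordinate projection of $W$ onto $\C v$, and put
$$\varepsilon_v=P\pi_vP^{-1}.$$
This is an even matrix of weight zero, and it commutes with $D$. Its entries are the products $\alpha_{wv}\beta_{vw'}$. In particular $u^p\varepsilon_v$ has entries in $B$.

To use these matrices we realize them by differential forms. Let $Y$ be a resolution of singularities of an integral subvariety of $X$, and let $H$ be the pullback of $\sO(1)$ to $Y$. Choose a Hermitian metric on $H$, with Chern connection $\nabla'+\db$ and curvature $\omega$. A holomorphic section $f$ of $H^t$ satisfies $\db\nabla'f=t\omega f$. So the algebra homomorphism
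$$\rho:B\to\bigoplus_tA^{*,*}(Y,H^t),\qquad f\mapsto f|_Y,\quad\partial f\mapsto\nabla'(f|_Y),\quad u\mapsto\omega,$$
satisfies $\rho\circ u\iota=\db\circ\rho$. It takes a matrix of weight zero over $B$ to a form with values in $\mathcal{E}nd(\sL_Y)$, and it takes $[D,\,\cdot\,]$ to $[\db+d,\,\cdot\,]$. Since $\int_Y\omega^{\dim Y}\neq0$, Stokes' theorem shows that
\begin{equation}\label{nonex}
\omega^i\text{ is not $\db$-exact for }0\le i\le\dim Y.
\end{equation}

For each integer $t$ we consider the power series
$$f_t(z)=\prod_s\bigl(1+(s-t)z\bigr)^{\nu_s}.$$

\begin{lemma}\label{trace}
Let $v$ be a basis vector of degree $t$ and let $1\le m\le r+1$. Assume that $m=1$ or that $v$ is odd. Let $c\geq0$ be an integer such that $u^c\,\varepsilon_v^{\otimes m}$ has entries in $B$. If
$$c+r+1-m\le n,$$
then the coefficient of $z^{r+1-m}$ in $f_t(z)$ is zero.
\end{lemma}

\begin{proof}
Put $k=r+1$. Let $A=\frac1{k!}\sum_\sigma\operatorname{sgn}(\sigma)\,\sigma$ be the antisymmetrizer on $W^{\otimes k}$, where permutations act with the sign rule. The matrix
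$$Z=u^c\,A\left(\varepsilon_v^{\otimes m}\otimes(\Theta-tu)^{\otimes(k-m)}\right)A$$
is even, has weight zero and has entries in $B$. It commutes with the differential induced by $D$ on $W^{\otimes k}\otimes B$.

We first compute its supertrace over $B'$. Conjugation by $P^{\otimes k}$ fixes $A$ and replaces $\varepsilon_v$ by $\pi_v$ and $\Theta$ by $uT$. For an even endomorphism $N$ of $W$, the supertrace of $A\,N^{\otimes k}$ is the part of degree $k$ in $N$ of
$$\det(1+N|W_{\rm even})\big/\det(1+N|W_{\rm odd}).$$
For $N=x\pi_v+z(T-t)$ this quotient is $(1+x)^{\pm1}f_t(z)$, with exponent $+1$ if $v$ is even and $-1$ if $v$ is odd. Let $\gamma$ be the coefficient of $z^{k-m}$ in $f_t$. Taking the coefficient of $x^mz^{k-m}$, we find
$$\str Z=\pm\binom km^{-1}\gamma\,u^{c+k-m}.$$

Now let $Y$ be a resolution of $X$. The image $\mathcal K$ of $A$ on $\sL_Y^{\otimes k}$ is an exact complex of vector bundles, since its homology is $\wedge^{r+1}\E_Y=0$. Choose a $C^\infty$ contraction $s$ of $\mathcal K$, so that $[d,s]=1$. Then $[\db+d,s]=1+[\db,s]$ is invertible and commutes with $\db+d$. Hence $s'=s(1+[\db,s])^{-1}$ satisfies $[\db+d,s']=1$. The form $\rho(Z)$ takes values in $\mathcal{E}nd(\mathcal K)$ and commutes with $\db+d$, so
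$$\rho(Z)=[\db+d,\,s'\rho(Z)]\qquad\text{and}\qquad\str\rho(Z)=\db\,\str(s'\rho(Z)).$$
Thus $\gamma\,\omega^{c+k-m}$ is $\db$-exact, and (\ref{nonex}) gives $\gamma=0$.
\end{proof}

\begin{lemma}\label{pos}
If $n\geq p+r$, then $\nu_t\geq1$ for every $t$ that is the degree of a basis vector. In particular $W=0$ if $r=0$.
\end{lemma}

\begin{proof}
Write $f_0(z)=\sum_i\gamma_iz^i$ and factor
$$q(\lambda)=\sum_{i=0}^r\gamma_i\lambda^{r-i}=\prod_{l=1}^r(\lambda+x_l),\qquad x_l\in\C.$$
Since $\sum\nu_s=r$, we have $f_t(z)=\sum_i\gamma_iz^i(1-tz)^{r-i}$. So the coefficient of $z^r$ in $f_t$ is $q(-t)$. By Lemma \ref{trace} with $m=1$ and $c=p$, the degree of every basis vector is one of the $x_l$.

The series $f_0(z)$ and $\prod(1+x_lz)$ agree up to order $r$. By Newton's identities,
$$\sum_s\nu_s\,s^i=\sum_lx_l^i\qquad(0\le i\le r).$$
Both sides involve only the numbers $x_l$, of which at most $r$ are distinct. By Vandermonde's determinant, $\nu_t$ is the number of indices $l$ with $x_l=t$.
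\end{proof}

We say that a degree is \emph{mixed} if it is the degree of some odd basis vector. A basis vector is \emph{pure} if its degree is not mixed. Pure vectors are therefore even.

\begin{lemma}\label{paths}
Let $v$ be an odd basis vector. If $\alpha_{w_1v}\cdots\alpha_{w_mv}\neq0$, there are paths from $v$ to $w_1,\dots,w_m$ such that no pure vector lies on two of them. If $\beta_{vw_1}\cdots\beta_{vw_m}\neq0$, the same holds for paths from $w_1,\dots,w_m$ to $v$.
\end{lemma}

\begin{proof}
We use induction on $\sum_i(j(w_i)-j(v))$. If all the $w_i$ equal $v$, there is nothing to prove. Otherwise number them so that $t(w_1)$ is maximal; then $w_1\neq v$. By (\ref{ra}) there is a $w'\to w_1$ with
$$\alpha_{w'v}\,\alpha_{w_2v}\cdots\alpha_{w_mv}\neq0.$$
Take paths to $w',w_2,\dots,w_m$ given by induction, and prolong the first one to $w_1$.

We must check that $w_1$, if it is pure, lies on none of the other paths. Degrees increase strictly along a path and $t(w_1)$ is maximal, so $w_1$ could only occur as an end point $w_i$ with $i>1$. But $w_1$ is even and $v$ is odd, so $\alpha_{w_1v}$ is a form of odd degree. Its square is zero, and the product in the statement would vanish.

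The second assertion is proved in the same way, using (\ref{rb}) and an index with $t(w_i)$ minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{syz}]
In both cases $n\geq p+r$, so Lemma \ref{pos} applies.

(1) If $W$ has no odd basis vector, then $d=0$ and exactness shows that $\sL$ is trivial. Suppose then that there are $\mu\geq1$ mixed degrees. Among them choose $t$ with $\nu=\nu_t$ minimal, and let $v$ be an odd basis vector of degree $t$. Let $\kappa$ be the number of pure vectors, which is the sum of the $\nu_s$ over the degrees that are not mixed. Then
\begin{equation}\label{count}
\nu\geq1,\qquad\mu\nu+\kappa\le r.
\end{equation}

Put $m=\nu+1$. A nonzero entry of $\varepsilon_v^{\otimes m}$ has the form
$$\pm\,\alpha_{w_1v}\cdots\alpha_{w_mv}\ \beta_{vw'_1}\cdots\beta_{vw'_m}.$$
It lies in $u^{-\ell}\Omega^\ell$, where $\ell=\sum_i(j(w_i)-j(w'_i))$. Lemma \ref{paths} gives $m$ paths leaving $v$ and $m$ paths arriving at $v$. Apart from $v$, the former involve only degrees greater than $t$ and the latter only degrees less than $t$. Joining them, we obtain $m$ paths through $v$, of total length $\ell$, such that no pure vector lies on two of them.

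The first of these paths has length at most $p$. The length of each of the other $\nu$ paths is the number of its vectors different from $v$. Each of them contains at most $\mu-1$ such vectors of mixed degree, and together they contain at most $\kappa$ pure vectors. By (\ref{count}),
$$\ell\le p+\nu(\mu-1)+\kappa\le p+r-\nu.$$
So $u^c\varepsilon_v^{\otimes m}$ has entries in $B$ for $c=p+r-\nu$. Since
$$c+r+1-m=p+2r-2\nu\le p+2r-2\le n,$$
Lemma \ref{trace} says that the coefficient of $z^{r-\nu}$ in $f_t$ is zero. On the other hand all the $\nu_s$ are nonnegative, so $f_t$ is a polynomial of degree exactly $\sum_{s\neq t}\nu_s=r-\nu$. This is a contradiction.

(2) After dualizing $\sL$ we may assume $a\le1$. We use induction on $r$, the case $r=0$ being contained in Lemma \ref{pos}. Let $r\geq1$ and let $t$ be the largest degree of a basis vector. Since $\nu_t\geq1$, there is an even basis vector $v$ of degree $t$. Since $a\le1$, we have $j(v)\le0$. By minimality $dv=0$, so $v$ defines a class
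$$\sigma\in\mathbb H^{j(v)}(X,\sL(-t))=H^{j(v)}(X,\E(-t)).$$

We claim that $\sigma$ has nonzero pullback to every resolution $Y$ of an integral subvariety of $X$ with $\dim Y\geq p$. Consider the row $\lambda=u^p(\beta_{vw})_w$. It has entries in $B$ and satisfies $\lambda(v)=u^p$. By Lemma \ref{diag} it also satisfies $\lambda D=u\iota\,\lambda$. Therefore $\rho(\lambda)$ is a map from the Dolbeault complex of $\sL_Y(-t)$ to $A^{*,*}(Y)$ that commutes with the differentials and sends $v$ to $\omega^p$. By (\ref{nonex}), $v$ is not a boundary. This proves the claim.

In particular $\sigma\neq0$. So $j(v)=0$ and $\sigma$ is a section of $\E(-t)$. If its zero locus were nonempty, it would have a component of dimension at least $n-r\geq p$, against the claim. Hence $\sigma$ vanishes nowhere. The quotient of $\sL$ by the summand $\sO(t)\subset\sL^0$ corresponding to $v$ is then a minimal long monad of type $(b,a)$ for the bundle $\E/\sO(t)$, which has rank $r-1$. It is trivial by induction, and so is $\sL$.
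\end{proof}

\begin{remark}
The inequality in (2) cannot be improved. The tangent bundle of $\PP^n$ has $(p,r)=(1,n)$, and for $n\geq3$ odd a null correlation bundle has $(p,r)=(2,n-1)$. In both cases $n=p+r-1$.
\end{remark}

\section{Splitting Criteria on Complete Intersections}

From now on $X\subset\PP^N$ is a complete intersection of dimension $n\geq2$. Thus $X=\operatorname{Proj}R$, where now
$$R=S/(f_1,\dots,f_c),\qquad S=\C[x_0,\dots,x_N],$$
and $f_1,\dots,f_c$ is a homogeneous regular sequence. We do not assume that $X$ is smooth, irreducible or reduced. We denote by $\m$ the irrelevant ideal of $R$ and put $U=\operatorname{Spec}R\setminus\{\m\}$. Since $R$ is Cohen--Macaulay of dimension $n+1$,
\begin{equation}\label{acm}
H^i(U,\sO_U)=0\qquad(1\le i\le n-1).
\end{equation}

\begin{definition}
A bundle $\E$ on $X$ has a \emph{gap of length $g\geq1$ after $a$} if $a\geq0$, $a+g\le n-1$ and
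$$H^{a+1}_*(\E)=\dots=H^{a+g}_*(\E)=0.$$
\end{definition}

\begin{theorem}\label{main}
Let $\E$ be a vector bundle of rank $r$ on a complete intersection $X$ of dimension $n>2r$. Then $\E$ splits if and only if it has a gap of length $2r-1$.
\end{theorem}

We need to present $\E$ by a long monad. On a complete intersection free resolutions are usually infinite, and the next lemma is what makes ours stop. We also write $\E$ for the pullback of $\E$ to $U$.

\begin{lemma}\label{CH}
If $n>2r$, every class $o\in\Ext^2_U(\E,\E)$ satisfies $o^r=0$ in $\Ext^{2r}_U(\E,\E)$.
\end{lemma}

\begin{proof}
Since $\wedge^{r+1}\E=0$, the endomorphism $\sum_\sigma\operatorname{sgn}(\sigma)\,\sigma$ of $\E^{\otimes(r+1)}$ is zero. In the derived category of $U$, compose it with
$$1\otimes o\otimes\dots\otimes o:\ \E^{\otimes(r+1)}\to\E^{\otimes(r+1)}[2r],$$
and take the partial trace over the last $r$ factors. Suppose that the cycle of $\sigma$ through the first factor has length $l_0$, and that the other cycles have lengths $l_1,l_2,\dots$. Then $\sigma$ contributes
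$$\operatorname{sgn}(\sigma)\,o^{\,l_0-1}\prod_{i\geq1}\tr(o^{\,l_i}).$$
No further signs occur, because $o$ has even degree. For $1\le l\le r$ the class $\tr(o^l)$ lies in $H^{2l}(U,\sO_U)$, which is zero by (\ref{acm}). So only the cycles of length $r+1$ contribute, and we get $(-1)^r\,r!\,o^r=0$.
\end{proof}

\begin{proposition}\label{finite}
Let $\E$ be a bundle of rank $r$ on $X$ with a gap of length $g$ after $a$. Assume either that $X=\PP^n$, or that $g\geq2r-1$ and $n>2r$. Then $\E$ has a minimal long monad of type $(b,a)$, where $b=n-1-a-g$.
\end{proposition}

\begin{proof}
Let $G=\mathbf R\Gamma(U,\E)$. This is a complex of graded $R$-modules with $H^i(G)=H^i_*(\E)$. The module $H^0(G)$ is finitely generated, and $H^i(G)$ has finite length for $0<i<n$. Put $M=\tau_{\le a}G$ and form the triangle
\begin{equation}\label{tri}
C\to M\to G\to C[1].
\end{equation}
Here $C=(\tau_{>a}G)[-1]$ has $\m$-torsion cohomology, and because of the gap
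\begin{equation}\label{Cdeg}
H^i(C)=0\qquad(i\le a+g+1).
\end{equation}
The restriction of $M$ to $U$ is $\E$, the map $M\to G$ is the adjunction map, and $C=\mathbf R\Gamma_\m(M)$.

Let $F$ be a minimal graded free resolution of $M$. Its terms are finitely generated, $F^j=0$ for $j>a$, and $dF\subset\m F$. We first show that $F$ is bounded. On $\PP^n$ this is Hilbert's syzygy theorem.

In the other case, lift the differential of $F$ to a matrix $\tilde d$ over $S$ and write $\tilde d^{\,2}=\sum_if_i\tilde\chi_i$. Forgetting the grading, the $\tilde\chi_i$ reduce to chain maps $\chi_i:F\to F[2]$, see \cite[\S1]{Ei}. We use the following theorem of Gulliksen (\cite{Gu}; see also \cite[Theorem 9.1.4]{Av}): for a finitely generated $R$-module $K$, these operators make $\Ext_R^*(K,\C)$ a finitely generated $\C[\chi_1,\dots,\chi_c]$-module. Far enough to the left, $F$ is the minimal resolution of a module. Hence $\Hom_R(F,\C)$ is also finitely generated over $\C[\chi_1,\dots,\chi_c]$.

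The restriction of $\chi_i$ to $U$ is a class in $\Ext^2_U(\E,\E)$, and its $r$-th power is zero by Lemma \ref{CH}. By adjunction, the composite
$$M\xrightarrow{\ \chi_i^r\ }M[2r]\longrightarrow G[2r]$$
is zero. By (\ref{tri}), $\chi_i^r$ factors through $C[2r]$. By (\ref{Cdeg}) the cohomology of $C[2r]$ lies in degrees at least $a+g+2-2r\geq a+1$, while that of $M$ lies in degrees at most $a$. So $\Hom(M,C[2r])=0$, and $\chi_i^r$ is null-homotopic on $F$. As $F$ is minimal, $\chi_i^r$ acts as zero on $\Hom_R(F,\C)$. This holds for every $i$, so $\Hom_R(F,\C)$ has finite dimension and $F$ is bounded.

Let $F^{-b'}$ be the leftmost nonzero term. We have
$$C=\mathbf R\Gamma_\m(F)=F\otimes_RH^{n+1}_\m(R)[-n-1].$$
By minimality, the differential kills $F^{-b'}\otimes\operatorname{Soc}H^{n+1}_\m(R)$, which is nonzero. Hence $H^{n+1-b'}(C)\neq0$. Now (\ref{Cdeg}) gives $n+1-b'\geq a+g+2$, that is, $b'\le b$. The sheafification of $F$ on $X$ is the required long monad.
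\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A split bundle has no intermediate cohomology. Conversely, suppose that $\E$ has a gap of length $2r-1$. By Proposition \ref{finite} it has a minimal long monad $\sL$ of length $p=n-2r$. By Theorem \ref{syz}(1), $\sL$ is trivial. So $\E=\sL^0$ splits.
\end{proof}

Placing the gap at the beginning or in the middle, we obtain analogues of the theorems of Evans--Griffith and of Mohan Kumar--Peterson--Rao.

\begin{corollary}\label{inner}
A bundle $\E$ of rank $r$ on a complete intersection of dimension $n$ splits in each of the following cases:
\begin{enumerate}
\item $n\geq2r+1$ and $H^i_*(\E)=0$ for $1\le i\le2r-1$;
\item $n\geq2r+2$ and $H^i_*(\E)=0$ for $2\le i\le n-2$.
\end{enumerate}
\end{corollary}

\begin{remark}
On $\Q_n$, part (2) shows that the conditions on the tensor products of $\E$ with the spinor bundles can be removed from the criterion of \cite[\S2]{Ma} when $r\le n/2-1$.
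\end{remark}

On projective space Proposition \ref{finite} holds for every gap, so we can use the full strength of Theorem \ref{syz}.

\begin{corollary}\label{proj}
A bundle $\E$ of rank $r\geq2$ on $\PP^n$ splits in each of the following cases:
\begin{enumerate}
\item $\E$ has a gap of length $2r-3$;
\item $r\le n-1$ and $H^i_*(\E)=0$ for $2\le i\le r$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) the long monad of Proposition \ref{finite} has length $n-2r+2$, and Theorem \ref{syz}(1) applies. In case (2) it has type $(n-r-1,1)$, and Theorem \ref{syz}(2) applies.
\end{proof}

For $r=n-2$, part (2) is the criterion of \cite{KPR}. For $r=2$, part (1) contains the splitting theorems of \cite{MR}.

\section{Rank $2$ Bundles with a Gap in Cohomology}

In rank $2$ the main theorem reads as follows.

\begin{corollary}\label{two}
Let $\E$ be a non-split rank $2$ bundle on a complete intersection of dimension $n\geq5$. Then among any three consecutive intermediate cohomology modules of $\E$ at least one is nonzero.
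\end{corollary}

\begin{remark}
Neither number can be lowered. The spinor bundles on $\Q_4$ have rank $2$ and $H^1_*=H^2_*=H^3_*=0$, so the hypothesis $n\geq5$ is needed. A Cayley bundle on $\Q_5$ is non-split of rank $2$ and has $H^2_*=H^3_*=0$ (see \cite{Ot2} and \cite[\S3]{Ma}), so two consecutive modules are not enough.
\end{remark}

By \cite{Kn}, an ACM bundle on $\Q_4$ is a sum of line bundles and twisted spinor bundles. So the only non-split rank $2$ bundles with a gap of length $3$ on the quadrics $\Q_n$, $n\geq4$, are the twists of the two spinor bundles on $\Q_4$. The theorem of \cite{Ma} for $n\geq6$ is the case in which all the $n-3$ inner modules vanish.

The Serre correspondence turns Corollary \ref{two} into a statement about subvarieties.

\begin{corollary}
Let $X$ be a complete intersection of dimension $n\geq5$. Let $Z\subset X$ be regularly embedded of codimension $2$, with $\det N_{Z/X}\simeq\sO_Z(e)$. If $H^i_*(\sI_{Z/X})=0$ for three consecutive values of $i$ in $\{1,\dots,n-2\}$, then $Z$ is the intersection of $X$ with two hypersurfaces.
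\end{corollary}

\begin{proof}
Since $H^2(X,\sO(-e))=0$, the Serre construction gives a rank $2$ bundle $\E$ and an exact sequence
$$0\to\sO_X\to\E\to\sI_{Z/X}(e)\to0.$$
For $1\le i\le n-2$ it yields $H^i_*(\E)\simeq H^i_*(\sI_{Z/X}(e))$. By Corollary \ref{two}, $\E$ splits. The two components of the section $\sO_X\to\E$ cut out $Z$, and they lift to forms on $\PP^N$.
\end{proof}

We close with what remains open. We do not know whether the length $2r-1$ in Theorem \ref{main} is optimal for $r\geq3$, or whether the hypothesis $\min(a,b)\le1$ can be removed from Theorem \ref{syz}(2). Hartshorne's conjecture, that rank $2$ bundles on $\PP^n$ split for large $n$ with no cohomological hypothesis, is not settled by these methods.

\begin{thebibliography}{MMS}

\bibitem[AL]{AL} B. Ang\'eniol, M. Lejeune-Jalabert, \emph{Calcul diff\'erentiel et classes caract\'eristiques en g\'eom\'etrie alg\'ebrique}, Hermann, Paris, 1989.

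\bibitem[Av]{Av} L. L. Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[BGS]{BGS} R.-O. Buchweitz, G.-M. Greuel, F.-O. Schreyer, \emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent. Math. 88 (1987), 165--182.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980), 35--64.

\bibitem[EG]{EG} E. G. Evans, P. Griffith, \emph{The syzygy problem}, Ann. of Math. 114 (1981), 323--333.

\bibitem[Fl]{Fl} G. Fl\o ystad, \emph{Monads on projective spaces}, Comm. Algebra 28 (2000), 5503--5516.

\bibitem[GV]{GV} I. Gessel, G. Viennot, \emph{Binomial determinants, paths, and hook length formulae}, Adv. Math. 58 (1985), 300--321.

\bibitem[Gu]{Gu} T. H. Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and intersection multiplicity}, Math. Scand. 34 (1974), 167--183.

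\bibitem[Ho]{Ho} G. Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. 14 (1964), 689--713.

\bibitem[Kl]{Kl} H. Kleppe, \emph{Deformation of schemes defined by vanishing of Pfaffians}, J. Algebra 53 (1978), 84--92.

\bibitem[Kn]{Kn} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987), 153--164.

\bibitem[KPR]{KPR} N. Mohan Kumar, C. Peterson, A. P. Rao, \emph{Monads on projective spaces}, Manuscripta Math. 112 (2003), 183--189.

\bibitem[KRR]{KRR} N. Mohan Kumar, A. P. Rao, G. V. Ravindra, \emph{On codimension two subvarieties in hypersurfaces}, arXiv:1005.3990.

\bibitem[Ma]{Ma} F. Malaspina, \emph{Monads and vector bundles on quadrics}, arXiv:math/0612512.

\bibitem[Ma2]{Ma2} F. Malaspina, \emph{Monads and rank three vector bundles on quadrics}, arXiv:math/0612515.

\bibitem[MR]{MR} F. Malaspina, A. P. Rao, \emph{Rank two bundles on $\PP^n$ with isolated cohomology}, Bull. London Math. Soc. 55 (2023), 2493--2504.

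\bibitem[MMS]{MMS} S. Marchesi, P. Macias Marques, H. Soares, \emph{Monads on projective varieties}, Pacific J. Math. 296 (2018), 155--180.

\bibitem[Ot1]{Ot1} G. Ottaviani, \emph{Some extensions of Horrocks criterion to vector bundles on Grassmannians and quadrics}, Ann. Mat. Pura Appl. 155 (1989), 317--341.

\bibitem[Ot2]{Ot2} G. Ottaviani, \emph{On Cayley bundles on the five-dimensional quadric}, Boll. Un. Mat. Ital. A (7) 4 (1990), 87--100.

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976), 306--381.

\bibitem[Qu]{Qu} D. Quillen, \emph{Superconnections and the Chern character}, Topology 24 (1985), 89--95.

\bibitem[Tr]{Tr} A. Tripathi, \emph{Rank 3 arithmetically Cohen--Macaulay bundles over hypersurfaces}, J. Algebra 478 (2017), 1--11.

\end{thebibliography}
\end{document}
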